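\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,bm}

\title[Few sign changes or few critical points]{Thue inequalities with few sign changes\\ or few critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ii{\mathrm{i}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
We bound the number of solutions of a Thue inequality $|F(x,y)|\le m$ of degree $n\ge3$ without assuming that any coefficient of $F$ vanishes. If the coefficients change sign $v$ times, there are $\ll m^{2/n}+vm^{1/n}$ positive solutions. If $F(z,1)$ has at most $t$ real critical points, as happens in Schmidt's class $C(t)$, there are $\ll m^{2/n}+t(1+\log\frac{\log 2n}{\log 2t})m^{1/n}$ solutions, and we show that this dependence on $n$ and $t$ is the true one. Even the equation $F(x,y)=1$ can have arbitrarily many solutions with $F\in C(5)$. For forms with $s+1$ nonzero coefficients and $n\ge 2s$, we also prove the conjecture of Mueller and Schmidt on values of $m$ that are small in terms of the height. That conjecture fails for cubic trinomials.
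\end{abstract}
\maketitle

\section{Introduction}

Throughout, $F(x,y)\in\Z[x,y]$ is a binary form of degree $n\ge3$ that is irreducible over $\Q$, and $m\ge1$ is a real number. By Thue's theorem, the number $N(F,m)$ of integer solutions of
\begin{equation}\label{1}
1\le |F(x,y)|\le m
\end{equation}
is finite, and by Mahler \cite{Mah} it grows like $m^{2/n}$. We write $P(F,m)$ for the number of primitive solutions, those with $\gcd(x,y)=1$. We write $N^+(F,m)$ and $P^+(F,m)$ for the same counts restricted to $x,y>0$. The discriminant of $F$ is $D(F)$, and its height $H(F)$ is the largest absolute value of a coefficient. Implied constants are absolute unless a subscript indicates otherwise.

A question of Siegel led to the search for bounds that depend on the number of terms of $F$ instead of its degree. For forms with $s+1$ nonzero coefficients, Schmidt \cite{S87} and Mueller and Schmidt \cite{MS88} obtained respectively
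\begin{equation}\label{old}
N(F,m)\ll (ns)^{1/2}m^{2/n}(1+\log m^{1/n}),\quad N(F,m)\ll s^2m^{2/n}(1+\log m^{1/n}),
\end{equation}
and the bound $\ll sm^{2/n}$ was conjectured in \cite{MS88}. Saradha and Sharma \cite{SS} lowered the factor $s^2$ under conditions on the exponents or on the coefficients. Akhtari and Bengoechea \cite{AB} proved $P(F,m)\ll s$ when $n\ge s^2$ and $m$ is small in terms of $D(F)$. Bengoechea's main theorem in \cite{Ben} states that $N(F,m)\ll sm^{2/n}$ for every $m$, provided that
\begin{equation}\label{bigD}
|D(F)|>(n(n-1))^{8n(n-1)}.
\end{equation}

In this paper we ask how much of the sparseness of $F$ such a bound really needs. We first remove \eqref{bigD} and replace $s$ by the smaller quantity that appears in Descartes' rule of signs.

\begin{thm}\label{thA}
Suppose that the sequence of coefficients of $F$ has $v$ changes of sign, zeros being ignored. Then
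$$
N^+(F,m)\ll |D(F)|^{-\frac1{n(n-1)}}m^{\frac2n}+(v+1)m^{\frac1n},\qquad P^+(F,m)\ll m^{\frac2n}+v.
$$
\end{thm}

Since $v\le s$ for both $F(x,y)$ and $F(-x,y)$, this contains the bound $N(F,m)\ll sm^{2/n}$. But it also gives bounds independent of the degree for forms with no zero coefficient, where $s=n$ and $v$ may be $1$.

Neither $s$ nor $v$ is invariant under $\mathrm{GL}_2(\Z)$, although $N(F,m)$ is. For this reason Schmidt \cite{S87} introduced the class $C(t)$ of irreducible forms $F$ for which every nontrivial real linear combination of $F_x$ and $F_y$ has at most $t$ zeros in $\PP^1(\R)$. A form with $s+1$ nonzero coefficients lies in $C(4s-2)$ \cite[Lemma 2]{S87}. This class is the setting for the first bound in \eqref{old}, with its factor $(nt)^{1/2}$, and for much of \cite{Ben}. One might expect the correct factor to be $t$. We show that it is $t\,\ell(n,t)$, where
$$
\ell(n,t)=1+\log\frac{\log 2n}{\log 2t}\qquad(1\le t\le n).
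$$

\begin{thm}\label{thB}
Let $1\le t\le n$, and suppose that $F_x(z,1)$ has at most $t$ real zeros, as is the case for $F\in C(t)$. Then
$$
N(F,m)\ll |D(F)|^{-\frac1{n(n-1)}}m^{\frac2n}+t\,\ell(n,t)\,m^{\frac1n},\qquad P(F,m)\ll m^{\frac2n}+t\,\ell(n,t).
$$
\end{thm}

\begin{thm}\label{thC}
\emph{(i)} Whenever $6\le t\le n$, there is a form $F\in C(t)$ of degree $n$ satisfying \eqref{bigD} such that, for all $m\ge 2^{14n}$,
$$
N(F,m)\gg t\,\ell(n,t)\,m^{1/n},\qquad P(F,m)\gg t\,\ell(n,t).
$$
\emph{(ii)} There are forms $F\in C(5)$ for which $F(x,y)=1$ has arbitrarily many integer solutions.
\end{thm}

So no bound in terms of $t$ and $m$ alone holds in Schmidt's class, and the theorem of \cite{Ben} does not extend to that class. (The argument in \cite[Section 5]{Ben} takes place in $C(4s-2)$. It bounds an auxiliary prime by a multiple of $m^{2/n}|D(F)|^{-1/(n(n-1))}$, so it needs this quantity to be $\gg1$. In our examples with $m=2^{14n}$ the quantity tends to $0$. We use no result of \cite{Ben}.) Part (ii) is only qualitative: we do not determine the exact order in $n$ when $m=1$.

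Our last result concerns small values of $m$. Mueller and Schmidt also conjectured that $P(F,m)$ is bounded in terms of $s$ and $\varepsilon$ when $m\le H(F)^{1-s/n-\varepsilon}$ (see \cite{MS88} and \cite[Section 1]{AB}). The results of \cite{AB} and \cite[Corollary 1.3]{Ben} compare $m$ with the discriminant instead, the latter in the range $m\le|D(F)|^{2/(5(n-1))}$. Let $M$ be the least Mahler measure of a form that is $\mathrm{GL}_2(\Z)$-equivalent to $F$.

\begin{thm}\label{thD}
Let $F$ have $s+1$ nonzero coefficients, let $v$ and $t$ be as in Theorems \ref{thA} and \ref{thB}, and let $0<\varepsilon\le1$. Suppose that $m\le B^{1-\varepsilon}$, where
$$
B=M,\qquad\text{or}\quad B=|D(F)|^{\frac1{2(n-1)}},\qquad\text{or}\quad n\ge2s\ \text{ and }\ B=H(F)^{1-\frac sn}.
$$
Then, with an absolute constant $c$,
$$
P^+(F,m)\ll v+e^{c/\varepsilon},\qquad P(F,m)\ll \min\bigl(s,\,t\,\ell(n,t)\bigr)+e^{c/\varepsilon}.
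$$
In particular, the conjecture just stated holds for $n\ge2s$. It is false for $(n,s)=(3,2)$.
\end{thm}

The threshold $M$ is the right one for each individual form, since $P(F,m)\gg(m/M)^{2/n}$ for $m\ge M$ by \eqref{upperM} below.

\section{Preliminaries}

\subsection{Discriminant, Mahler measure, and a norm attached to $F$}

Let $\alpha_1,\dots,\alpha_n$ be the roots of $f(z)=F(z,1)$. Write $F(\bm v)=\prod_i\det(\bm v,\bm a_i)$ with $\bm a_i\in\C^2$ proportional to $(\alpha_i,1)$, so that $|D(F)|=\prod_{i\ne j}|\det(\bm a_i,\bm a_j)|$. By definition,
\begin{equation}\label{defM}
M=\min\ \prod_{i=1}^n\max\bigl(|\det(\bm x_1,\bm a_i)|,|\det(\bm x_2,\bm a_i)|\bigr),
\end{equation}
the minimum being over the bases $\bm x_1,\bm x_2$ of $\Z^2$. A minimizing basis satisfies
\begin{equation}\label{upperM}
|F(X\bm x_1+Y\bm x_2)|\le M(|X|+|Y|)^n\qquad(X,Y\in\C).
\end{equation}

For $\gamma\in\mathrm{SL}_2(\R)$, let $\|\bm v\|$ be the Hermitian length of $\gamma\bm v$. We fix $\gamma$ so that
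$$
J=\prod_{i=1}^n\|\bm a_i\|^{1/n}
$$
is least. This normalization goes back to Julia (see \cite{SC}), and was applied to Diophantine inequalities by Thunder \cite{Th}. The minimum exists: if $\gamma$ has singular values $\kappa\ge\kappa^{-1}$, then $\|\bm a_i\|\gg_F\kappa^{-1}$ for all $i$, and $\|\bm a_i\|\gg_F\kappa$ for all but one $i$, so that $J^n\gg_F\kappa^{n-2}$.

We identify $z\in\C$ with $(z:1)$ and $\infty$ with $(1:0)$, and use on $\PP^1(\C)$ the chordal metric
$$
d(\bm v,\bm w)=\frac{|\det(\bm v,\bm w)|}{\|\bm v\|\,\|\bm w\|}\le1.
$$
Put $L_i(\bm v)=\det(\bm v,\bm a_i)/\|\bm a_i\|$, so that $|L_i(\bm v)|=\|\bm v\|d(\bm v,\alpha_i)$, and
$$
\Delta=|D(F)|^{\frac1{2n(n-1)}},\qquad h=1+\log J,\qquad T=m^{1/n}.
$$
Then
\begin{equation}\label{FD}
|F(\bm v)|=J^n\prod_i|L_i(\bm v)|,\qquad \prod_{i\ne j}d(\alpha_i,\alpha_j)=(\Delta/J)^{2n(n-1)}.
\end{equation}
By \eqref{FD}, and by comparison with the norm that makes a minimizing basis in \eqref{defM} orthonormal,
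\begin{equation}\label{chain}
1\le\Delta\le J\le\sqrt2\,M^{1/n}.
\end{equation}

\begin{lemma}\label{balance}
For every $\omega\in\PP^1(\C)$, at least $2n/5$ roots satisfy $d(\omega,\alpha_i)>1/e$.
\end{lemma}
\begin{proof}
Write $d_i=d(\omega,\alpha_i)$, and suppose first that $\omega$ is real. Scaling the norm by $e^{-\tau/2}$ along $\omega$ and by $e^{\tau/2}$ in the orthogonal direction multiplies $\|\bm a_i\|^2$ by $e^{-\tau}(1-d_i^2)+e^\tau d_i^2$. Since $J$ is minimal, differentiation at $\tau=0$ gives $\sum d_i^2=n/2$. So the Hermitian forms $\sum|L_i(\bm v)|^2$ and $\frac n2\|\bm v\|^2$ agree on $\R^2$. Both have real coefficients, hence they agree on $\C^2$. Thus $\sum(1-d_i^2)=n/2$ for every $\omega$, and at most $n/(2-2e^{-2})<3n/5$ roots have $d_i\le1/e$.
\end{proof}

For a primitive $\bm x\in\Z^2$ with $\|\bm x\|\ge1$, define
$$
\mu(\bm x)=J\prod_{i=1}^n\max\bigl(|L_i(\bm x)|,\|\bm x\|^{-1}\bigr)^{1/n}\le J\|\bm x\|.
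$$

\begin{lemma}\label{mu}
We have $\log\mu(\bm x)\ge\frac1n\log M-1$ and $\log\mu(\bm x)\ge\log\Delta+\frac2{25}\log\|\bm x\|-1$.
\end{lemma}
\begin{proof}
Complete $\bm x$ to a basis of $\Z^2$ by a vector $\theta\bm x+\bm w$, with $|\theta|\le1/2$ and $\bm w$ orthogonal to $\bm x$. Then $|L_i(\bm w)|\le\|\bm w\|=\|\bm x\|^{-1}$, and \eqref{defM} gives $M\le(\frac32\mu(\bm x))^n$.

Next, let $k=k(\sigma)$ be the number of roots with $d(\bm x,\alpha_i)\le e^{-\sigma}$, and put $\tau=2\log\|\bm x\|$. Then
$$
\log\mu(\bm x)=\log J+\int_0^\tau\Bigl(\frac12-\frac kn\Bigr)d\sigma.
$$
From $d(\alpha_i,\alpha_j)\le2\max(d(\bm x,\alpha_i),d(\bm x,\alpha_j))$ and \eqref{FD} we get
$$
\log J\ge\log\Delta-\frac{\log2}2+\int_0^\tau\frac{k(k-1)}{2n(n-1)}\,d\sigma.
$$
The two integrands add up to $(n-k)(n-k-1)/(2n(n-1))\ge0$. For $\sigma\ge1$, Lemma \ref{balance} gives $n-k\ge\max(2,2n/5)$, so this sum is at least $1/25$.
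\end{proof}

\subsection{Rational approximations}

For $\bm x\in\Z^2\setminus\{0\}$ and a point $\omega\in\PP^1(\C)$ with $d(\bm x,\omega)>0$, put
$$
q_\omega(\bm x)=-\log\bigl(\|\bm x\|^2d(\bm x,\omega)\bigr).
$$
The usual gap principle takes the following form.

\begin{lemma}\label{gap}
Let $\bm x,\bm x'\in\Z^2$ be linearly independent, with $\|\bm x\|\le\|\bm x'\|$ and $q_\omega(\bm x),q_\omega(\bm x')\ge2$. Then $q_\omega(\bm x)\le2\log(\|\bm x'\|/\|\bm x\|)$.
\end{lemma}
\begin{proof}
With $R=\|\bm x'\|/\|\bm x\|$, the triangle inequality gives $1\le|\det(\bm x,\bm x')|\le Re^{-q_\omega(\bm x)}+e^{-2}$. So $\log R\ge q_\omega(\bm x)-1\ge q_\omega(\bm x)/2$.
\end{proof}

We use the Thue--Siegel principle of Bombieri and Schmidt \cite[p.~74]{BS}. Let $|\bm x|=\max(|x|,|y|)$, let $M(F)$ be the Mahler measure of $F$, take $a=0.01$ and $b=0.02$, and put
$$
\lambda=\frac{\sqrt{2(n+a^2)}}{1-b}<0.84n,\qquad A=\frac1{a^2}\Bigl(\log M(F)+\frac n2\Bigr).
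$$
If $\alpha$ is a root of $f$, and two primitive vectors $\bm x,\bm x'$ both satisfy
\begin{equation}\label{verygood}
|\alpha-x/y|<(4e^A|\bm x|)^{-\lambda},
\end{equation}
then the principle states that
\begin{equation}\label{TS}
\log(4e^A|\bm x'|)\le\frac{(n+a^2)(n-1)}{2(b^2-a^2)}\log(4e^A|\bm x|).
\end{equation}

\begin{lemma}\label{lTS}
There is an absolute constant $c_0$ such that, for each root $\alpha$, only $O(1)$ primitive vectors satisfy $\log\|\bm x\|\ge c_0nh$ and $d(\bm x,\alpha)\le\|\bm x\|^{-0.9n}$.
\end{lemma}
\begin{proof}
The statement is invariant under $\mathrm{GL}_2(\Z)$. By Gauss reduction we may assume that the standard basis satisfies $\|\bm e_1\|\|\bm e_2\|\le2$. After exchanging the variables if necessary, $|\alpha|\le1$. Since $1\le|F(\bm e_j)|^{1/n}\le J\|\bm e_j\|$ for $j=1,2$, both vectors have norm at most $2J$. Hence
$$
|\bm v|/(2J)\le\|\bm v\|\le4J|\bm v|\qquad(\bm v\in\C^2).
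$$
It follows that $M(F)\le(2J^2)^n$, that $A\ll nh$, and that $|x-\alpha y|\le16J^2|\bm x|\,d(\bm x,\alpha)$. If $c_0$ is large, the vectors in question therefore satisfy $|y|\ge|\bm x|/2$,
$$
|\alpha-x/y|\le|\bm x|^{-0.88n},\qquad |\bm x|>(4e^A)^{21},
$$
and so also \eqref{verygood}. For two independent ones with $|\bm x|\le|\bm x'|$ we get $|\bm x'|\ge\frac12|\bm x|^{0.88n-1}\ge|\bm x|^{n/2}$, whereas \eqref{TS} gives $\log|\bm x'|\ll n^2\log|\bm x|$. So there are $O(1)$ of them.
\end{proof}

\section{General strategy for Theorems \ref{thA} and \ref{thB}}\label{sstrat}

We prove the two theorems together. In \emph{Case A}, that of Theorem \ref{thA}, put $I=(0,\infty)$, $t=v+1$ and $\ell=1$. In \emph{Case B}, that of Theorem \ref{thB}, put $I=\R$ and $\ell=\ell(n,t)$. Let $P$ denote $P^+(F,m)$ in Case A and $P(F,m)$ in Case B.

\medskip
\noindent\textbf{Definition of the centres.} The \emph{centres} are $0$, $\infty$ and the zeros of $ff'$ in $I$. By Descartes' rule in Case A and Rolle's theorem in Case B, there are at most $2t+3$ of them.

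\medskip
In sections \ref{sstrat}--\ref{smed}, a \emph{solution} means a primitive solution $\bm x=(x,y)$ of \eqref{1} such that $y>0$, $\|\bm x\|\ge1$, and $x/y$ lies in $I$ and is not a centre. Independent integer vectors satisfy $\|\bm x\|\|\bm x'\|\ge1$, so up to sign this omits only $O(t)$ of the vectors counted by $P$. To each solution we assign a centre $\omega(\bm x)$ nearest to it in the metric $d$, and we put
$$
\Gamma(\bm x)=\log(\mu(\bm x)/T).
$$

\noindent\textbf{Definitions of small, medium and large solutions.} Let $c_1,c_2\ge1$ be absolute constants, to be fixed in sections \ref{smed} and \ref{slarge}. A solution is \emph{small} if $\Gamma(\bm x)<c_1$. It is \emph{large} if it is not small and $\log\|\bm x\|\ge c_2n(h+\log T)$. Otherwise it is \emph{medium}. We also put
$$
X_0=\max\Bigl(c_1,\frac1n\log\frac Mm-1\Bigr),\qquad W=2+\frac{\log T}{X_0},\qquad \Theta=\max\Bigl(0,\log\frac T\Delta\Bigr).
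$$

\begin{prop}\label{psmall}
There are $\ll T^2/\Delta^2$ small solutions.
\end{prop}

\begin{prop}\label{plarge}
There are $\ll t$ large solutions.
\end{prop}

\begin{prop}\label{pmed}
There are $\ll t\ell+t\dfrac{\log W}{\log2t}+\Bigl(\dfrac\Theta{X_0}\Bigr)^2$ medium solutions.
\end{prop}

Assume these propositions, and let $P_S$ be the number of small solutions. By separating the cases $W\le2t$ and $W>2t$ we see that $t\log W/\log2t\ll t+W^2$. As $\Theta/X_0\le W$, we obtain
\begin{equation}\label{PW}
P\ll P_S+t\ell+W^2.
\end{equation}
Since $W\le2+\log T$, this gives $P\ll T^2+t\ell$, the second bound in each theorem. Since $\Theta\le T/\Delta$, the propositions also give
$$
P\ll T^2/\Delta^2+t\ell(1+\log T).
$$
A solution of \eqref{1} with $\gcd(x,y)=k$ has $k\le T$, and comes from a primitive one with $T/k$ in place of $T$. Summing over $k$ and using $\sum_{k\le T}\log(T/k)\le T$, we get $\ll T^2/\Delta^2+t\ell T$ in all. This is the first bound in each theorem.

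The three propositions are proved in sections \ref{ssmall}--\ref{smed}. Theorem \ref{thD} is deduced from \eqref{PW} in section \ref{sD}. Section \ref{sC}, which is independent of the others, contains the proof of Theorem \ref{thC}.

\section{Small solutions, proof of Proposition \ref{psmall}}\label{ssmall}

To a small solution $\bm x$ we attach the set
$$
U_{\bm x}=\bigl\{\bm v\in\R^2:\ \tfrac12\|\bm x\|\le\|\bm v\|\le\|\bm x\|,\ \ d(\bm v,\bm x)\le\tfrac14\|\bm x\|^{-2}\bigr\},
$$
which has area $\gg1$. If $U_{\bm x}$ meets $U_{\bm x'}$, then $R=\|\bm x'\|/\|\bm x\|$ lies in $[\frac12,2]$ and $|\det(\bm x,\bm x')|\le\frac14(R+R^{-1})<1$, so $\bm x=\bm x'$. For $\bm v\in U_{\bm x}$ we have $|L_i(\bm v)|\le|L_i(\bm x)|+\|\bm x\|^{-1}$, hence
$$
|F(\bm v)|^{1/n}\le2\mu(\bm x)\le2e^{c_1}T.
$$
By Bean's theorem \cite{Bean}, the region $|F|\le1$ has area at most $16\Delta^{-2}$. So the disjoint sets $U_{\bm x}$ lie in a region of area $\ll T^2/\Delta^2$, and the proposition follows.

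\section{Large solutions, proof of Proposition \ref{plarge}}\label{slarge}

The idea of using the real zeros of $ff'$ to single out few roots is due to Schmidt \cite{S87} and to Mueller and Schmidt \cite[Lemma 7]{MS88}. Their lemma loses a factor $n^{800\log^2n}$ in the distance to the nearest root. By averaging over all the roots we lose only a constant.

\begin{lemma}\label{mono}
Let $\bm x$ be any solution, and put $\delta=d(\bm x,\omega(\bm x))$. Then
$$
T\ge|F(\bm x)|^{1/n}\gg J\|\bm x\|\prod_{i=1}^n\max\bigl(d(\bm x,\alpha_i),\delta\bigr)^{1/n}.
$$
\end{lemma}
\begin{proof}
Let $\bm w$ be a real multiple of $(1,0)$ with $|\det(\bm x,\bm w)|=\delta\|\bm x\|^2/4$. Since $\delta\le d(\bm x,\infty)$, we have $\|\bm w\|\le\|\bm x\|/4$. Hence $d(\bm x+\sigma\bm w,\bm x)\le\delta/3$ for $-1\le\sigma\le1$. This segment meets no centre, so its ratios $x/y$ stay in $I$ and $|F|$ is monotonic on it. Changing the sign of $\bm w$ if necessary, we get
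$$
\log|F(\bm x)|\ge\int_0^1\log|F(\bm x+\sigma\bm w)|\,d\sigma.
$$
For complex $a,b$ we have $\int_0^1\log|a+\sigma b|\,d\sigma\ge\log\max(|a|,|b|)-O(1)$, as one sees by separating the cases $|a|\ge2|b|$ and $|a|<2|b|$. We apply this to each factor $L_i$ in \eqref{FD}. By the triangle inequality,
$$
|\det(\bm x,\bm w)|\le|L_i(\bm x)|\,\|\bm w\|+|L_i(\bm w)|\,\|\bm x\|.
$$
So $\max(|L_i(\bm x)|,|L_i(\bm w)|)\ge\|\bm x\|\max(d(\bm x,\alpha_i),\delta/5)$, and the lemma follows.
\end{proof}

Fix a centre $\omega$ and a root $\alpha$ nearest to $\omega$. Let $\bm x$ be a large solution with $\omega(\bm x)=\omega$. Every other root $\alpha'$ satisfies
$$
d(\alpha,\alpha')\le2d(\omega,\alpha')\le4\max(d(\bm x,\alpha'),\delta),
$$
and $\prod_{\alpha'\ne\alpha}d(\alpha,\alpha')\ge J^{-2n^2}$ by \eqref{FD}. Lemma \ref{mono} now gives
$$
d(\bm x,\alpha)^{1/n}\ll TJ^{2n}/\|\bm x\|.
$$
We fix $c_2\ge c_0$ so large that this implies $d(\bm x,\alpha)\le\|\bm x\|^{-0.9n}$. By Lemma \ref{lTS}, each centre has $O(1)$ large solutions.

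\section{Medium solutions, proof of Proposition \ref{pmed}}\label{smed}

\subsection{The roots that matter}

In Case B we put $\mathcal R=\{1,\dots,n\}$. In Case A we use the set given by the next lemma, whose first step is the classical count of roots in a sector (compare Obreschkoff \cite{Ob}).

\begin{lemma}\label{signs}
In Case A there is a set $\mathcal R$ of at most $10t$ indices such that every solution satisfies $\sum_{i\notin\mathcal R}\max(q_{\alpha_i}(\bm x),0)\le6n$.
\end{lemma}
\begin{proof}
We may assume that $n>10t$. Number the roots so that $\theta_i=|\arg\alpha_i|\in[0,\pi]$ is nondecreasing, and write $f=\sum a_kz^k$. Let $\theta\in(0,\pi)$ differ from all the $\theta_i$. The coefficients of the nonzero polynomial
$$
\re f(\rho e^{\ii\theta})=\sum_k a_k\cos(k\theta)\rho^k
$$
change sign at most $v+n\theta/\pi+1$ times. By Descartes' rule, the net change of $\arg f$ along each of the rays $\arg z=\pm\theta$ is at most $\pi(v+n\theta/\pi+2)$. By the argument principle, the sector $|\arg z|<\theta$ contains at most $2n\theta/\pi+v+2$ roots. Thus $i\le2n\theta_i/\pi+2t$, and
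$$
\sigma_i:=\sin(\theta_i/2)\ge\theta_i/\pi\ge i/(4n)\qquad(i\ge4t).
$$
We take $\mathcal R=\{1,\dots,4t\}$.

Since $x,y\ge1$, we have $|x-\alpha_iy|\ge\sigma_i(x+|\alpha_i|y)\ge\sigma_i(1+|\alpha_i|)$. Hence $\sigma_i\sigma_j|\alpha_i-\alpha_j|\le|x-\alpha_iy|\,|x-\alpha_jy|$, and so
$$
\sigma_i\sigma_j\,d(\alpha_i,\alpha_j)\le\|\bm x\|^2d(\bm x,\alpha_i)\,d(\bm x,\alpha_j)\le e^{-q_{\alpha_i}(\bm x)}.
$$
Given $i>4t$, Lemma \ref{balance} provides an index $j\ge2n/5>4t$ with $d(\alpha_i,\alpha_j)>1/e$. Then $\sigma_j\ge1/10$, so $q_{\alpha_i}(\bm x)\le\log(n/i)+5$. It remains to note that $\sum_{i\le n}\log(n/i)\le n$.
\end{proof}

\noindent\textbf{Definition of $p_i(\bm x)$.} For a solution $\bm x$, let $p_i(\bm x)=\min(q_{\alpha_i}(\bm x),q_{\omega(\bm x)}(\bm x))$ if this minimum is at least $2$, and let $p_i(\bm x)=0$ otherwise.

\medskip
With $\delta$ as in Lemma \ref{mono}, we have
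$$
\max\bigl(d(\bm x,\alpha_i),\|\bm x\|^{-2}\bigr)\le e^{p_i(\bm x)+2}\max\bigl(d(\bm x,\alpha_i),\delta\bigr).
$$
So Lemma \ref{mono} gives $\Gamma(\bm x)\le\frac1n\sum_ip_i(\bm x)+O(1)$. By Lemma \ref{signs}, the indices outside $\mathcal R$ contribute $O(1)$. We can therefore fix $c_1$ so that every medium solution satisfies
\begin{equation}\label{key}
\sum_{i\in\mathcal R}p_i(\bm x)\ge\tfrac12n\Gamma(\bm x).
\end{equation}
In particular, medium solutions have $q_{\omega(\bm x)}(\bm x)\ge2$.

\subsection{Two moments}

The first bound below sums the gap principle over the roots, in the manner of Bombieri and Schmidt \cite{BS}. The second sums it over pairs of roots and compares the result with the discriminant. It is the source of the iterated logarithm.

\begin{lemma}\label{block}
Let $X,K\ge1$ and $\kappa=K+\Theta/X$. The number of medium solutions with $X\le\Gamma(\bm x)<KX$ is
$$
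\ll t+\min\Bigl(\frac{|\mathcal R|\kappa}n,\ \frac{h\kappa}X+\frac{\kappa^2}n\Bigr).
$$
\end{lemma}
\begin{proof}
By Lemma \ref{mu}, these solutions satisfy $0\le2\log\|\bm x\|\le Z$, where $Z=50\kappa X$. For each centre, remove one solution of largest norm among those assigned to it. Call the remaining set $\mathfrak X$. By Lemma \ref{gap}, each $\bm x\in\mathfrak X$ has $q_{\omega(\bm x)}(\bm x)\le Z$, and so $p_i(\bm x)\le Z$ for all $i$.

Fix $i$, order by norm the $\bm x\in\mathfrak X$ with $p_i(\bm x)>0$, and apply Lemma \ref{gap} with $\omega=\alpha_i$ to consecutive ones. The values $p_i(\bm x)$ other than the last add up to at most $Z$. Hence
\begin{equation}\label{first}
\sum_{\bm x\in\mathfrak X}p_i(\bm x)\le2Z.
\end{equation}
With \eqref{key} this gives $|\mathfrak X|\,nX/2\le2Z|\mathcal R|$, which is the first bound.

Now fix $i\ne j$ and put $p_{ij}=\min(p_i,p_j)$. Let $\bm x^*\in\mathfrak X$ have the largest norm among those with $p_{ij}>0$, if there are any. In the same way,
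$$
\sum_{\bm x\in\mathfrak X}p_{ij}(\bm x)\le2\log\|\bm x^*\|+p_{ij}(\bm x^*)\le\log\frac2{d(\alpha_i,\alpha_j)},
$$
because both roots lie within $\|\bm x^*\|^{-2}e^{-p_{ij}(\bm x^*)}$ of $\bm x^*$. By \eqref{FD}, the sum of the right side over all $i\ne j$ is at most $2n^2h$. We square \eqref{key}, use $p_ip_j\le Z\min(p_i,p_j)$, and bound the terms $i=j$ by \eqref{first}. This yields
$$
|\mathfrak X|\,n^2X^2/4\le Z(2n^2h+2nZ),
$$
which is the second bound.
\end{proof}

\subsection{Counting the intervals}

By \eqref{chain} we have $h\le3+X_0+\log T$, so $h+\log T\ll WX_0$. By Lemma \ref{mu} and the bound $\mu(\bm x)\le J\|\bm x\|$, every medium solution satisfies
$$
X_0\le\Gamma(\bm x)\ll nWX_0.
$$
We cover this range by intervals $[X_k,X_{k+1})$ with $X_{k+1}=K_kX_k$.

In Case A we take $K_k=n$. We need $\ll1+\log W/\log n$ intervals. By the first bound in Lemma \ref{block}, the $k$th contains $\ll t+\Theta/X_k$ medium solutions.

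In Case B we take
$$
K_k=\begin{cases}2t&\text{if }X_k<2h,\\ \min(\sqrt n,\,tX_k/h)&\text{if }X_k\ge2h.\end{cases}
$$
We use the first bound in Lemma \ref{block} when $X_k<2h$ and the second otherwise. The $k$th interval then contains $\ll t+(\Theta/X_k)^2$ medium solutions. We reach $X_k\ge2h$ after $\ll1+\log W/\log2t$ steps. From then on $tX_k/h$ is at least $2t$, and it is squared at each step until it exceeds $\sqrt n$. This takes $\ll\ell(n,t)$ steps. After that $K_k=\sqrt n$, and $\ll1+\log W/\log n$ further steps exhaust the range.

In both cases $K_k\ge\sqrt3$ and $\log2t\ll\log n$. Summing over $k$ gives Proposition \ref{pmed}.

\section{Small values of $m$, proof of Theorem \ref{thD}}\label{sD}

We use Tur\'an's lemma (see \cite[Chapter 1]{Naz}). There is an absolute constant $C\ge1$ such that, for distinct integers $n_0,\dots,n_s$, complex numbers $b_k$ and $0<\eta\le1$,
\begin{equation}\label{turan}
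\max_k|b_k|\le(C/\eta)^s\max_{|\theta|\le\eta}\Bigl|\sum_{k=0}^sb_ke^{\ii n_k\theta}\Bigr|.
\end{equation}

\begin{lemma}\label{height}
If $F$ has $s+1$ nonzero coefficients and $n\ge2s$, then $H(F)^{1-s/n}\le(3C)^nM$.
\end{lemma}
\begin{proof}
Let $\bm x_j=(x_j,y_j)$, $j=1,2$, be a minimizing basis in \eqref{defM}. From $x_1y_2-x_2y_1=\pm1$ we get $x_1x_2y_1y_2\ge0$. After changing the sign of $\bm x_2$ if necessary, $x_1x_2\ge0$ and $y_1y_2\ge0$. Then $(x,y)=\bm x_1+\bm x_2$ has $xy\ne0$ and $|y|=|y_1|+|y_2|$. Since $(1,0)=\pm(y_2\bm x_1-y_1\bm x_2)$, the bound \eqref{upperM} gives
$$
|F(xe^{\ii\theta},y)|\le3^nM\qquad(|\theta|\le1/|xy|).
$$
By \eqref{turan}, each monomial of $F(x,y)$ has modulus at most $E|xy|^s$, where $E=(3C)^nM$. By symmetry we may now assume $|x|\ge|y|$. The monomial in $x^n$ gives $|x|^{n-s}\le E|y|^s$. The monomial with the largest coefficient gives $H(F)|y|^{n-s}\le E|x|^s$. Eliminating $x$, we find
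$$
H(F)^{n-s}\le E^n|y|^{s^2-(n-s)^2}\le E^n.\qedhere
$$
\end{proof}

By \eqref{chain} and Lemma \ref{height}, we have $B^{1/n}\ll M^{1/n}$ for each of the three choices of $B$. So $m\le B^{1-\varepsilon}$ implies
$$
\frac1n\log\frac Mm\ge\varepsilon\log T-O(1).
$$
Hence $W\ll1/\varepsilon$. If there is a small solution, then Lemma \ref{mu} forces $\varepsilon\log T\ll1$, and Proposition \ref{psmall} gives $P_S\ll e^{c/\varepsilon}$. Now \eqref{PW} gives $P\ll t\ell+e^{c/\varepsilon}$ in both Cases A and B. The bound in terms of $s$ follows from Case A applied to $F(\pm x,y)$.

It remains to treat $(n,s)=(3,2)$. The Pell equation $k^2+k+1=3l^2$ has infinitely many positive solutions with $k$ even. Indeed, starting from $(22,13)$, we may multiply $2k+1+l\sqrt{12}$ by powers of $97+28\sqrt{12}$. Here $l$ is odd. Put $a=3(k-1)$, so that $al^2=k^3-1$, and
$$
F(x,y)=ax^3-3kxy^2+2ly^3.
$$
This form is Eisenstein at $2$, and $H(F)\asymp k$. With $w=kx-ly$ we have
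$$
k^3F(x,y)=-ly^3-3y^2w+3alyw^2+aw^3.
$$
Hence $|F(\bm x)|\ll k^{1/4}\nu(\bm x)^3$, where $\nu(\bm x)=\max(|y|k^{-3/4},|w|k^{-1/4})$ is a norm whose unit ball has area $4$.

For integral $\bm x\ne0$, the number $y+3lw$ is divisible by $k$, and $3l=\sqrt3k+O(1)$. So $y=k(j-\sqrt3w)+O(|w|)$ for some $j\in\Z$. As $\sqrt3$ is badly approximable, $|w|\le k^{1/4}$ implies $|y|\gg k^{3/4}$ when $k$ is large. Thus $\nu(\bm x)\gg1$, and by Minkowski's second theorem $\Z^2$ has a basis on which $\nu\ll1$. It follows that $P(F,H(F)^{3/10})\gg k^{1/30}$. Since $3/10<1-s/n$, the conjecture fails.

\section{Forms with many solutions, proof of Theorem \ref{thC}}\label{sC}

We build a real polynomial $g$ with nested clusters of nonreal roots. We show that polynomials with nearly the same roots satisfy Schmidt's condition, and then round $g$ to a polynomial with integer coefficients. The notation of this section is independent of that of the previous ones, and $n$ is larger than a suitable absolute constant until the proof of part (i).

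\subsection{The real model}

Let $u\ge1$ be a power of $2$, let $b_1=40u\lceil\log n\rceil$ and $b_{j+1}=b_j^4$. Assume that $b_1^2\le n$, and let $r$ be the largest index with $b_r^2\le n$. Put
$$
y_0=1,\qquad y_j=2^{b_j},\qquad k_j=\lceil n/b_j^2\rceil\qquad(1\le j\le r).
$$
Define $\chi\in\{0,1\}$ and the integer $k_0$ by $n=\chi+2k_0+2u\sum_{j\ge1}k_j$. Then
\begin{equation}\label{Q}
2u\sum_{j\ge1}k_j\le\frac n{\log^2n},\qquad Q:=\prod_{j\ge1}y_j^{2uk_j}\le2^{8un/b_1}\le2^{n/\log n}.
\end{equation}
The \emph{node of level $0$} is $0$. The \emph{nodes of level $j\ge1$} are
$$
z_{\nu j}=1+\frac\nu u+\frac1{y_1}+\dots+\frac1{y_j}\in(1,2)\qquad(0\le\nu<u).
$$
A node of level $j$ has denominator exactly $y_j$. Write $\omega_\nu=z_{\nu r}$.

Given parameters $\eta_0,\dots,\eta_r\in[-14,0]$, define $\rho_0,\dots,\rho_r>0$ by
$$
\rho_0^{2k_0}=2^{n\eta_0},\qquad \prod_{l=1}^j\rho_l^{2k_l}=2^{n\eta_j}y_j^{-n}\quad(1\le j\le r).
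$$
Then $\rho_0\le1$, and $b_j^3/5\le\log_2(1/\rho_j)\le b_j^3$ for $j\ge1$. Consequently
\begin{equation}\label{rho}
\rho_1<n^{-7},\qquad \rho_{j+1}<n^{-7}\rho_j,\qquad |z_{\nu j}-\omega_\nu|\le\rho_j\qquad(j\ge1).
\end{equation}
Our model is the polynomial of degree $n$
$$
g(z)=2^{12n}(z+1)^\chi(z^2+\rho_0^2)^{k_0}\prod_{\nu=0}^{u-1}\prod_{j=1}^r\bigl((z-\omega_\nu)^2+\rho_j^2\bigr)^{k_j}.
$$
We attach the roots $\omega_\nu\pm\ii\rho_j$ to the node $z_{\nu j}$, and the other roots to the node $0$. A root has the level of its node.

The distance from $z_{\nu j}$ to $\omega_\nu\pm\ii\rho_l$ lies in $[\rho_l,2\rho_l]$ when $1\le l\le j$. Its distance to any other root, of level $l\ge0$ say, lies in $[1/y_l,3]$. The distance from $0$ to any root other than $\pm\ii\rho_0$ lies in $[1,3]$. Hence every node $z$ of level $j\ge0$ satisfies
\begin{equation}\label{value}
Q^{-1}\le2^{-n(12+\eta_j)}\,y_j^n\,g(z)\le3^n.
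\end{equation}

Around each distinct root of $g$ we draw an open disc, of radius $\rho_0/100$ at level $0$ and of radius $n^{-3}\rho_j$ at level $j\ge1$. These discs are disjoint. Let $\Omega\subset\C$ be the complement of their union. It contains the nodes.

\begin{lemma}\label{class}
Let $N\ge1$, and let $F$ be an irreducible integral form of degree $Nn$. Suppose that $f(z)=F(z,1)$ has $N$ times as many roots as $g$ in each disc. Then $F\in C(2u+3+N\chi)$.
\end{lemma}
\begin{proof}
The nonreal zeros of a nontrivial real combination of $F_x$ and $F_y$ are those of $f\Phi$, where
$$
\Phi(z)=\frac1N\sum_{f(\alpha)=0}\frac1{z-\alpha}-\frac n{z-c}.
$$
Here $c\in\R\cup\{\infty\}$, and the last term is absent if $c=\infty$. We count the zeros in the upper half plane, with multiplicity.

Let $\zeta$ be a root of $g$ of level $j$ in that half plane. If $j\ge1$, then on the circle $|z-\zeta|=n^{-2}\rho_j$ we have $(z-\zeta)\Phi(z)=k_j(1+O(1/n))$. This is because $c$, and the roots of $f$ in the other discs, are at distance $\gg\rho_j$. If $j=0$, they are at distance at least $0.8\rho_0$ from the circle $|z-\zeta|=\rho_0/10$, on which therefore
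$$
\re\bigl((z-\zeta)\Phi(z)\bigr)\ge\tfrac{10}{11}k_0-\tfrac14n>0.
$$
In both cases the argument principle shows that $f\Phi$ has $Nk_j-1$ zeros inside the circle.

Call a pair $(\nu,j)$ with $j\ge1$ \emph{good} if $j<r$ and $|c-\omega_\nu|\notin[n^{-3}\rho_j,n^3\rho_j]$. By \eqref{rho}, at most $u+1$ pairs are not good. For a good pair we put $w=z-\omega_\nu$, and replace the circle by the boundary of the half annulus
$$
\rho_j/n<|w|<n\rho_j,\qquad \operatorname{Im}w>0.
$$
On this boundary, $w/(z-\alpha)$ is $1+O(n^{-2})$ if $|\alpha-\omega_\nu|\le n^{-3}\rho_j$, and is $O(n^{-2})$ if $|\alpha-\omega_\nu|\ge n^3\rho_j$. The same holds with $c$ in place of $\alpha$. The remaining roots lie in the discs around $\omega_\nu\pm\ii\rho_j$, and for them it is $w/(w\mp\ii\rho_j)+O(n^{-3})$. Hence
$$
w\Phi(z)=\frac{(\kappa+2k_j)w^2+\kappa\rho_j^2}{w^2+\rho_j^2}+O(1/n),
$$
where $\kappa$ is $2\sum_{l>j}k_l$ or $2\sum_{l>j}k_l-n$. In either case $\kappa$ and $\kappa+2k_j$ are nonzero integers of the same sign and of modulus at most $n$. So the fraction has modulus at least $1/2$ on the boundary, and has exactly one zero and one pole inside. Thus $\Phi$ has winding number $0$, and $f\Phi$ has $Nk_j$ zeros in the half annulus.

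The regions used are disjoint. So there are at least $N(n-\chi)/2-u-2$ zeros in the upper half plane, and as many in the lower one. Of the $Nn-1$ zeros in $\PP^1(\C)$, at most $2u+3+N\chi$ are real.
\end{proof}

\subsection{Rounding}

\begin{lemma}\label{round}
Let $z_1,\dots,z_K$ be rational numbers with denominators $Y_1,\dots,Y_K$, and put $\Pi_a(z)=\prod_{b<a}Y_b(z-z_b)$. Let $B_{K+1}=\Pi_{K+1}$. For $a\le K$ let $B_a=\Pi_aR_a$, where $R_a\in\R[z]$ has degree at most $K-a+1$ and $R_a(z_a)=Y_a^{-(K-a+1)}$. Then every real polynomial of degree at most $K$ that is divisible by $\Pi_{a}$ differs from an element of $\Z[z]$ by a sum $\sum_{b\ge a}\theta_bB_b$ with $0\le\theta_b<1$.
\end{lemma}
\begin{proof}
We use descending induction on $a$, the case $a=K+1$ being clear. Write the polynomial as $\Pi_aR$, and write $Y_a^{K-a+1}R(z_a)=j+\theta_a$ with $j\in\Z$ and $0\le\theta_a<1$. Choose $\lambda\in\Z[z]$ of degree at most $1$ with $\lambda(z_a)=1/Y_a$. After subtraction of $j\Pi_a\lambda^{K-a+1}+\theta_aB_a$, the polynomial becomes divisible by $\Pi_{a+1}$.
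\end{proof}

List the roots $\zeta_1,\dots,\zeta_n$ of $g$, with multiplicity, in order of nonincreasing level, and let $z_a$ be the node of $\zeta_a$. Lemma \ref{round} applies with $K=n$ and
$$
B_a=\Pi_a\cdot\re\prod_{b=a}^n\frac{z-\zeta_b}{Y_a(z_a-\zeta_b)},
$$
the real part being taken coefficientwise. Put $\Pi=\Pi_{n+1}=B_{n+1}$.

On $\Omega$, the ratio $|z-z_b|/|z-\zeta_b|$ is at most $101$ at level $0$ and at most $3n^3$ at the other levels. By \eqref{Q}, a product of these ratios over distinct $b$ is at most $110^n$. Since $\Omega$ and $|g|$ are invariant under conjugation, we have on $\Omega$
\begin{equation}\label{Ba}
\Bigl|\frac{B_a}g\Bigr|\le\frac{110^nQ}{V_a},\qquad\text{where}\quad V_a=2^{12n}\prod_{b=a}^nY_a|z_a-\zeta_b|.
\end{equation}
In particular, $|\Pi/g|\le1/4$ on $\Omega$.

\subsection{Proof of part (i)}

It is enough to find $F\in C(t)$ satisfying \eqref{bigD} with $\gg t\,\ell(n,t)$ primitive solutions of $|F|\le2^{14n}$. Their multiples then give the bound for $N(F,m)$.

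Suppose first that $\ell(n,t)$ is below an absolute constant. Let $s=\lfloor(t+2)/4\rfloor$, let $p$ be a large prime, and take
$$
F=y^n+px^{n-s+1}\prod_{j=1}^{s-1}(x-jy).
$$
This form is Eisenstein at $p$ as a polynomial in $y$, and $p$ divides $D(F)$. It has $s+1$ nonzero coefficients, so it lies in $C(4s-2)\subset C(t)$. Moreover $F(j,1)=1$ for $0\le j<s$, as required.

Otherwise $n$ is large. Let $u$ be the largest power of $2$ with $2u+4\le t$. Since $\log b_1\ll\log2t+\log\log n$, we have $\log n/\log b_1\gg(\log 2n/\log2t)^{1/2}$. So $b_1^2\le n$ and $r\gg\ell(n,t)$.

Take all $\eta_j=0$, so that $\rho_0=1$. If $a=n+1$ or $z_a=0$, then $V_a=2^{12n}$. For the other $a$, we have $Y_a\le Y_b$ when $b<a$, and \eqref{value} gives
$$
V_a=\frac{Y_a^ng(z_a)}{\prod_{b<a}Y_a|z_a-\zeta_b|}\ge\frac{2^{12n}}{3^nQ^2}.
$$
By \eqref{Q} and \eqref{Ba}, $|B_a/g|\le8^{-n}$ on $\Omega$ for every $a$. Lemma \ref{round}, applied to $(g-z^n-2)/4$, yields $f\in\Z[z]$ of degree $n$ with
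$$
f\equiv z^n+2\pmod4,\qquad |f-g|<\tfrac12|g|\ \text{ on }\Omega.
$$
The form $G(x,y)=y^nf(x/y)$ is irreducible by Eisenstein's criterion. It lies in $C(2u+4)$ by Rouch\'e's theorem and Lemma \ref{class}. By \eqref{value}, the $ur$ nodes $z_{\nu j}$ give primitive solutions of $|G(x,y)|\le2^{14n}$, and all of them have $y_1\mid y$.

Finally, put $F(x,y)=G(x,y_1y)$. This form also lies in $C(t)$, and $|F|\le2^{14n}$ has at least $ur\gg t\,\ell(n,t)$ primitive solutions. It satisfies \eqref{bigD} because $|D(F)|\ge y_1^{n(n-1)}$ and $y_1>n^{16}$.

\subsection{Proof of part (ii)}

We now round a high power of the model, following the idea of Fekete and Szeg\H{o} \cite{FS} as extended to several points by Cantor \cite{Ca}. Take $u=1$, and $n$ even and so large that $r$ is as large as we wish. Let $\bm x_j=(x_j,y_j)$, $0\le j\le r$, be the primitive vectors corresponding to the nodes.

By \eqref{value}, we can write $\frac1n\log_2(y_j^ng(x_j/y_j))=12+\eta_j+e_j(\eta)$ with continuous functions $e_j$ satisfying $|e_j|\le2$. By Brouwer's theorem, the map $\eta\mapsto(-12-e_j(\eta))_j$ has a fixed point in $[-14,0]^{r+1}$. With this choice of $\eta$,
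$$
g(x_j/y_j)=y_j^{-n}\qquad(0\le j\le r).
$$
These are linear conditions over $\Q$. So they also hold for some $g_1\in\Q[z]$ of degree $n$ with $|g_1-g|<|g|/2$ on $\Omega$. On $\Omega$ we then have $|\Pi/g_1|\le1/2$, and all the $|B_a/g_1|$ are bounded by some number $C_1$. Fix $l_0\ge1$ with $6(n+1)C_12^{-l_0}<1/2$.

It is well known that some integral form $E$ of degree $k\ge1$ takes the value $1$ at every $\bm x_j$. Indeed, suppose that $E$ does so at $\bm x_0,\dots,\bm x_{j-1}$, and put $E_0(\bm x)=\prod_{l<j}\det(\bm x_l,\bm x)$. Then $E(\bm x_j)$ is prime to $E_0(\bm x_j)$, so a high power of it is $1$ modulo $E_0(\bm x_j)$. From that power of $E$ we subtract a suitable multiple of $E_0$ times a power of a linear form equal to $1$ at $\bm x_j$.

The polynomial $U=g_1^k-E(z,1)^n$ vanishes at every node, so $\Pi^{l_0}$ divides $U^{nl_0}$ in $\Q[z]$. For large $N=kN'$ we get
$$
g_1^N\equiv f_1:=\sum_{b<nl_0}\binom{N'}bE(z,1)^{n(N'-b)}U^b\pmod{\Pi^{l_0}}.
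$$
We take $N'$ so divisible that $f_1\in\Z[z]$. The denominators $y_j$ and the values $f_1(x_j/y_j)=y_j^{-Nn}$ are $3$-adic units. So $\Pi$ keeps its degree modulo $3$, and $f_1$ is prime to $\Pi$ modulo $3$. For a fixed modulus in $\mathbb F_3[z]$, every coprime residue class contains irreducible polynomials of every sufficiently large degree \cite[Theorem 4.8]{Ro}. After adding an integral multiple of $\Pi^{l_0}$, we may therefore assume that $f_1$ has degree $Nn$ and that its reduction modulo $3$ is irreducible of that degree.

We apply Lemma \ref{round} to $(g_1^N-f_1)/3$, with $K=Nn$ and the list $z_1,\dots,z_n$ repeated $N$ times. The required polynomials are
$$
\Pi^l\,g_1^{N-l-1}B_a\quad(0\le l<N,\ 1\le a\le n)\qquad\text{and}\qquad\Pi^N,
$$
and those with $l<l_0$ are not used. We obtain $f\in\Z[z]$ of degree $Nn$ with $f\equiv f_1\pmod3$ and
$$
|f/g_1^N-1|\le3(n+1)C_1\sum_{l\ge l_0}2^{-l}<\tfrac12\qquad\text{on }\Omega.
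$$
The form $F(x,y)=y^{Nn}f(x/y)$ is irreducible, and it lies in $C(5)$ by Rouch\'e's theorem and Lemma \ref{class}. Each $F(\bm x_j)$ is an integer between $1/2$ and $3/2$. So $F(x,y)=1$ has at least $r+1$ solutions, which completes the proof.

\begin{thebibliography}{99}

\bibitem{AB} S. Akhtari and P. Bengoechea, \emph{Representation of integers by sparse binary forms}, arXiv:1906.03705.

\bibitem{Bean} M. A. Bean, \emph{An isoperimetric inequality for the area of plane regions defined by binary forms}, Compositio Math. \textbf{92} (1994), 115--131.

\bibitem{Ben} P. Bengoechea, \emph{Thue inequalities with few coefficients}, arXiv:2008.11031.

\bibitem{BS} E. Bombieri and W. M. Schmidt, \emph{On Thue's equation}, Invent. Math. \textbf{88} (1987), 69--81.

\bibitem{Ca} D. G. Cantor, \emph{On an extension of the definition of transfinite diameter and some applications}, J. Reine Angew. Math. \textbf{316} (1980), 160--207.

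\bibitem{FS} M. Fekete and G. Szeg\H{o}, \emph{On algebraic equations with integral coefficients whose roots belong to a given point set}, Math. Z. \textbf{63} (1955), 158--172.

\bibitem{Mah} K. Mahler, \emph{Zur Approximation algebraischer Zahlen III}, Acta Math. \textbf{62} (1933), 91--166.

\bibitem{MS88} J. Mueller and W. M. Schmidt, \emph{Thue's equation and a conjecture of Siegel}, Acta Math. \textbf{160} (1988), 207--247.

\bibitem{Naz} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. \textbf{5} (1994), 663--717.

\bibitem{Ob} N. Obreschkoff, \emph{Verteilung und Berechnung der Nullstellen reeller Polynome}, Deutscher Verlag der Wissenschaften, Berlin, 1963.

\bibitem{Ro} M. Rosen, \emph{Number Theory in Function Fields}, Graduate Texts in Math. 210, Springer, 2002.

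\bibitem{SS} N. Saradha and D. Sharma, \emph{Contributions to a conjecture of Mueller and Schmidt on Thue inequalities}, arXiv:1603.06837.

\bibitem{S87} W. M. Schmidt, \emph{Thue equations with few coefficients}, Trans. Amer. Math. Soc. \textbf{303} (1987), 241--255.

\bibitem{SC} M. Stoll and J. E. Cremona, \emph{On the reduction theory of binary forms}, J. Reine Angew. Math. \textbf{565} (2003), 79--99.

\bibitem{Th} J. L. Thunder, \emph{Asymptotic estimates for the number of integer solutions to decomposable form inequalities}, Compositio Math. \textbf{141} (2005), 271--292.

\end{thebibliography}

\end{document}
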